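# A proof of Gaifman's conjecture on relatively categorical theories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that if a countable complete theory $T$ is categorical over a predicate $P$, then every model of the theory of $P$ is the $P$-part of a model of $T$. This settles a conjecture of Gaifman from 1974. We characterise relative categoricity by the atomicity of certain finite systems of models. It follows that relative categoricity is absolute, and that it is implied by relative categoricity below $\aleph_\omega$.

## Introduction

Let $T$ be a complete theory with quantifier elimination in a countable relational language $L$, and let $P$ be a unary predicate defining an infinite set. Write $P(M)$ for the substructure of $M$ defined by $P$, and $T^P$ for its theory. This is the formulation of [P2]. Gaifman's formulation, in which $P$ carries only a sublanguage, reduces to it by the uniform reduction property [H1, §12.5].

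The theory $T$ is *relatively categorical* if, for all $M,M'\models T$, every isomorphism $P(M)\to P(M')$ extends to an isomorphism $M\to M'$. It is *relatively $\kappa$-categorical* if this holds when $|P(M)|=\kappa$. It has the *Gaifman property* if every model of $T^P$ is $P(M)$ for some $M\models T$.

**Gaifman's conjecture** ([G]; see [P2, Conjecture 1.3]). *Every relatively categorical theory has the Gaifman property.*

### Previous results

The conjecture was proved for theories rigid over $P$ by Gaifman, for abelian groups with a distinguished subgroup by Hodges [H2], and for almost internal covers by Pillay [P2]. For arbitrary relatively categorical $T$, existence was known over models of $T^P$ of size at most $\aleph_1$ [P2]. Shelah [S2] obtained the Gaifman property from the stronger hypothesis that $T$ remains relatively categorical in forcing extensions.

The Gaifman property is also known under stability hypotheses when $P$ is stably embedded. These include full stability over $P$ (Usvyatsov [U]), $n$-stability over $P$ for all $n$ (Shelah–Usvyatsov [SU]), and simplicity of $T$ (announced by Bays, Kaplan and Simon; see [P2]). The conjecture is recorded as open in [SU], [P2] and [Z].

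### New results

Call $T$ *1-cardinal* if it has no models $M\prec N$ with $M\ne N$ and $P(M)=P(N)$. Equivalently, $|M|=|P(M)|$ for all $M\models T$.

A *$k$-cube* is a structure $\mathbf N=(N;F_1,\dots,F_k)$, where $N\models T$ and the *faces* $F_j$ are unary predicates, such that
$$(F_j;F_1\cap F_j,\dots,F_{j-1}\cap F_j)\prec(N;F_1,\dots,F_{j-1})\qquad(1\le j\le k).$$
Thus a $(k+1)$-cube is an elementary pair of $k$-cubes, and the $k$-cubes form an elementary class. Put
$$\partial\mathbf N=F_1\cup\dots\cup F_k,\qquad B(\mathbf N)=\partial\mathbf N\cup P(N).$$
The cube is *atomic* if the $L$-structure $N$ is atomic over $B(\mathbf N)$. Let $(\mathrm{At}_k)$ be the statement that every $k$-cube is atomic.

**Theorem A.** *For each $n<\omega$ the following are equivalent.*

1. *$T$ is relatively $\aleph_m$-categorical for all $m\le n$.*
2. *$T$ is 1-cardinal and $(\mathrm{At}_k)$ holds for all $k\le n$.*

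*They imply that every model of $T^P$ of size at most $\aleph_{n+1}$ is the $P$-part of a model of $T$.*

**Theorem B.** *Suppose that $T$ is relatively $\aleph_n$-categorical for every $n<\omega$. Then:*

1. *$T$ has the Gaifman property.*
2. *$T$ is relatively categorical.*
3. *For $M,N\models T$, every elementary embedding $P(M)\to P(N)$ extends to an elementary embedding $M\to N$.*

*In particular, Gaifman's conjecture is true.*

No finite set of cardinals $\aleph_n$ suffices in B(2), by the examples of Hart and Shelah [HS]. Statement B(3) for relatively categorical $T$ appears as [H1, Lemma 12.5.5], but Pillay [P2] explains that it had not been proved.

**Corollary C.** *Relative categoricity of $T$ is absolute between transitive models of ZFC containing $T$.*

### Method

Our argument has a parallel in Chatzidakis's work on difference closures [C]. She works over sets containing the whole fixed field. On the positive side, isolation persists when the base is suitably enlarged, so prime models and isomorphisms can be built one piece at a time. On the negative side, a system of equations all of whose finite strengthenings have several completions prevents the existence of a closure.

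A similar alternative arises for the sets $B(\mathbf N)$, with $P$ in place of the fixed field. Her finite tuple that captures an internal type over the fixed field [C, Lemma 3.4] also has a counterpart here, the tuple $c_0$ of Lemma 4.4.

The positive side (§2) uses Shelah's induction on cardinality and dimension [S1, S2]. The main work (§§3–5) is to turn a non-atomic $n$-cube into two non-isomorphic models over one $P$-part of size at most $\aleph_n$, without diamonds or forcing. The use of finite supports along $\omega_n$ was suggested by Mitchell's theorem on derived limits [M].

## 1. Preliminaries

We use one result from the literature on relative categoricity.

**Fact** ([P1]; [H1, §12.5]; [P2, §1]). *$T$ is relatively $\aleph_0$-categorical if and only if $T$ is 1-cardinal and $(\mathrm{At}_0)$ holds.*

**From now on, $T$ is 1-cardinal and satisfies $(\mathrm{At}_0)$.** We work in a monster model $\mathfrak M$ and write $P$ for $P(\mathfrak M)$. Formulas and types are in $L$ unless stated otherwise.

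If $B\subseteq N\prec\mathfrak M$, a formula isolating a type over $B\cup P(N)$ also isolates a type over $B\cup P$, by elementarity. Hence:

> **(1.1)** For finite tuples $a,b$ in a model $N$, the type $\operatorname{tp}(a/bP)$ is isolated by a formula over $b\cup P(N)$.

A *$P$-map* is a map $h$ such that $h\cup\mathrm{id}_P$ is elementary. If $B$ is small, then $\operatorname{tp}(a/BP)$ is implied by a small subset, by (1.1). So a $P$-map with small domain extends to any larger small set.

Write $B\perp_C D$ if $\operatorname{tp}(B/CP)\vdash\operatorname{tp}(B/CDP)$. This relation is symmetric in $B$ and $D$. It is preserved if elements of $B\cup D$ are added to $C$. When it holds, $P$-maps on $C\cup B$ and $C\cup D$ that agree on $C$ *glue*: their union is a $P$-map.

Let $A$ be the $P$-part of a small model. As in [PS], call $B$ *$A$-complete* if every formula over $A\cup B$ with a solution in $P$ has a solution in $A$. This property has finite character and is preserved by $P$-maps. Every subset of a model with $P$-part $A$ is $A$-complete. Conversely, if $A$ and $B$ are countable and $B$ is $A$-complete, the omitting types theorem gives a model containing $B$ with $P$-part $A$.

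**Lemma 1.1.** *Let $N$ be countable and $A=P(N)\subseteq B\subseteq N$. Suppose that the isolated types over $B$ are dense, which holds if $N$ is atomic over $B$. Then every model containing $B$ with $P$-part $A$ is atomic over $B$. In particular, $\operatorname{tp}(a/B)$ is isolated whenever $B\cup a$ is $A$-complete.*

*Proof.* Such a model has an elementary submodel that contains $B$ and is atomic over $B$. The two are equal by 1-cardinality. ∎

## 2. Atomic cubes give uniqueness and existence

**Lemma 2.1.** *If $\mathbf N\prec\mathbf N'$ are cubes, a formula isolating a type over $B(\mathbf N)$ isolates a type over $\partial\mathbf N'\cup P$. So if $\mathbf N$ is atomic, then $N\perp_{\partial\mathbf N}\partial\mathbf N'$. Moreover, $(\mathrm{At}_k)$ need only be checked for countable cubes.*

*Proof.* The statement "$\theta(x)$ decides $\varphi(x,b)$ for every $b$ in $B(\mathbf N)$" is first order in the cube. ∎

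**Lemma 2.2.** *Let $\mathbf N$ be a $k$-cube. Assume either that $|N|\le\aleph_m$ and $(\mathrm{At}_j)$ holds for $k\le j\le k+m$, or that $(\mathrm{At}_j)$ holds for all $j$. Then every elementary map $h$ from $B(\mathbf N)$ into a model $N'$ extends to an elementary embedding $N\to N'$.*

*Proof.* We use induction on $|N|$, for all $k$ at once. Countable atomic models are prime.

If $N$ is uncountable, write $\mathbf N$ as the union of a continuous elementary chain of smaller cubes $\mathbf N_i$. We build increasing embeddings $h_i:N_i\to N'$ that agree with $h$ on $B(\mathbf N_i)$. The inductive hypothesis gives $h_0$, and we take unions at limits.

By Lemma 2.1, $h_i\cup h$ is elementary. The $(k+1)$-cube $(\mathbf N_{i+1};N_i)$ satisfies $B(\mathbf N_{i+1};N_i)=B(\mathbf N_{i+1})\cup N_i$. The inductive hypothesis for this cube gives $h_{i+1}$. ∎

Let $L_k$ be the language of $k$-cubes, and regard $B(\mathbf N)$ as an $L_k$-substructure of $\mathbf N$. Consider the following statements about $L_k$-structures $B$ of size at most $\lambda$.

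- $\mathrm{Ex}(k,\lambda)$: if $B\equiv B(\mathbf N)$ for a $k$-cube $\mathbf N$, then $B=B(\mathbf N')$ for some $k$-cube $\mathbf N'$.
- $\mathrm{Ex}'(k,\lambda)$: if $B\succ B(\mathbf N)$ for a $k$-cube $\mathbf N$, then $B=B(\mathbf N')$ for some $\mathbf N'\succ\mathbf N$.

**Lemma 2.3.** *If $(\mathrm{At}_k)$ holds for $k\le n$, then $\mathrm{Ex}(0,\aleph_{n+1})$ holds. If $(\mathrm{At}_k)$ holds for all $k$, then $\mathrm{Ex}(k,\lambda)$ and $\mathrm{Ex}'(k,\lambda)$ hold for all $k$ and $\lambda$.*

*Proof.* Assume $(\mathrm{At}_k)$. For countable $k$-cubes, an isomorphism $B(\mathbf N)\to B(\mathbf N')$ is $L$-elementary by quantifier elimination. By atomicity it extends to an isomorphism of cubes. We need two observations.

(a) If $(B(\mathbf N),b)\equiv(B(\mathbf N'),b')$, then $(\mathbf N,b)\equiv(\mathbf N',b')$. Indeed, Löwenheim–Skolem and alternating elementary chains reduce this to countable cubes with $(B(\mathbf N),b)\cong(B(\mathbf N'),b')$. By compactness, every $\emptyset$-definable relation that a cube induces on $B(\mathbf N)$ is $\emptyset$-definable in the structure $B(\mathbf N)$.

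(b) In a countable cube, a formula isolating an $L$-type over $B(\mathbf N)$ isolates an $L_k$-type over it. This holds because any two realisations are conjugate under an automorphism fixing $B(\mathbf N)$ pointwise.

Now let $\mathbf N^*$ be a $k$-cube and let $B_0\prec B(\mathbf N^*)$ be countable. Let $\mathbf C$ be empty, or a countable elementary subcube with $B(\mathbf C)\subseteq B_0$. By (b) and (a), every nonempty subset of $B(\mathbf N^*)$ that is $L_k$-definable over $C\cup B_0$ meets $B_0$. Omitting types gives:

> $(*)$ There is a $k$-cube $\mathbf N'$ with $B(\mathbf N')=B_0$, and with $\mathbf C\prec\mathbf N'$ if $\mathbf C$ is nonempty.

In both $\mathrm{Ex}$ and $\mathrm{Ex}'$ we may assume, by compactness, that $B\prec B(\mathbf N^*)$ for some $\mathbf N^*\succ\mathbf N$. So $(*)$ gives $\mathrm{Ex}(k,\aleph_0)$ and $\mathrm{Ex}'(k,\aleph_0)$.

Next, $\mathrm{Ex}(k+1,\lambda)$ implies $\mathrm{Ex}'(k,\lambda)$. Regard $B'=N\cup B$ as a substructure of $(\mathbf N^*;N)$. Take a countable elementary substructure of $(\mathbf N^*,N,B)$, and let $C$ and $B_0$ be its intersections with $N$ and $B$. By $(*)$ there is a $(k+1)$-cube $(\mathbf N';C)$ with
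$$B(\mathbf N';C)=C\cup B_0\prec B'.$$
So $\mathrm{Ex}(k+1,\lambda)$ applies to $B'$. The resulting $(k+1)$-cube is the required elementary pair.

Finally, let $\lambda$ be uncountable. If $\mathrm{Ex}(k,\mu)$ and $\mathrm{Ex}'(k,\mu)$ hold for all infinite $\mu<\lambda$, then $\mathrm{Ex}(k,\lambda)$ follows by taking the union of an elementary chain. Both assertions now follow by induction. ∎

## 3. Stretching a non-atomic cube

**Throughout §§3–5, $n\ge1$, $(\mathrm{At}_k)$ holds for $k<n$, and $(\mathrm{At}_n)$ fails.**

### Shapes

A *functor* $E$ takes linear orders to models of $T$ and order embeddings to elementary embeddings. We require $E(S)$ to be the union of the $E(w)$ for finite $w\subseteq S$. If $a\in E(w)$, we call $w$ a *support* of $a$. We use the same letter for an order embedding and the map it induces.

"DLO" means a nonempty dense linear order without endpoints. A *$k$-shape* is an order divided into pieces,
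$$S=X_1+J_1+X_2+\dots+X_k+J_k+X_{k+1},$$
where $X_1$ and the *directions* $J_j$ are DLOs, and each other $X_j$ is a DLO or empty. The shape is *simple* if $X_2,\dots,X_{k+1}$ are all empty, and *full* if none is.

Write $S'\prec S$ if $S'$ is a $k$-shape contained piecewise in $S$, with the same empty pieces. Given a functor $E$, put
$$\partial S=\bigcup_jE(S-J_j),\qquad A(S)=P(E(S)).$$

**Lemma 3.1.** *The structure $(E(S);E(S-J_k),\dots,E(S-J_1))$ is a $k$-cube. If $S'\prec S$, the inclusion of the corresponding cubes is elementary. Also $\bigcap_{j\in s}E(S-J_j)=E(S-\bigcup_{j\in s}J_j)$.*

*Proof.* Piece-preserving isomorphisms between finite subsets of $S'$ and $S$ form a back-and-forth system. So do the maps they induce under $E$. These maps preserve the faces, because they can be extended to any further finite support. This proves the second assertion.

Now $S-J_j\prec S$ when both are regarded as shapes with directions $J_{j+1},\dots,J_k$. The other two assertions follow. ∎

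We call $S$ *atomic* if this cube is atomic.

For a countable shape $S$, call a formula $\psi(x)$ with arbitrary parameters *wide* if it is consistent with uncountably many complete types over $\partial S\cup A(S)$. When $E(S)$ is countable, this is equivalent to the existence of a *splitting tree*: formulas $\varphi_\eta(x)$ over $\partial S\cup A(S)$, for $\eta\in2^{<\omega}$, such that
$$\psi\wedge\bigwedge_{i<|\eta|}\varphi_{\eta|i}^{\eta(i)}$$
is consistent for every $\eta$. Here $\varphi^1=\varphi$ and $\varphi^0=\neg\varphi$.

**Proposition 3.2.** *There is a functor $E$, taking countable orders to countable models, with the following properties.*

- **(E1)** *The countable simple $n$-shape is not atomic.*
- **(E2)** *Let $D\subseteq E(S)^{\rm eq}$ be infinite and definable, and let $u\subseteq S$ be finite and nonempty. There is $d\in D$ such that, for every $S'\supseteq S$,*
$$d\notin\operatorname{dcl}^{\rm eq}\Big(\bigcup\{E(w):w\subseteq S'\text{ finite},\ u\not\subseteq w\}\Big).$$
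- **(E3)** *Let $S$ be a countable shape and $R(x,y)$ a formula over $E(S)$. If $R(x,q)$ is wide for some tuple $q$ in $P$, then it is wide for some $q$ in $A(S)$.*

The rest of this section proves the proposition. Later sections use only its statement.

### Iterated ultrapowers

Fix a nonprincipal ultrafilter $U$ on $\omega$. For a structure $Y$ and a finite order $w$, let $Y[w]$ be the ultrapower by the iterated product of $U$ on $\omega^w$. The least element of $w$ corresponds to the outermost quantifier "for $U$-almost all". For arbitrary $S$, let $Y[S]$ be the direct limit. There is a natural inclusion $Y[S+S']\subseteq(Y[S'])[S]$.

A *power* is a finite composite $\Psi$ of operations $Y\mapsto Y[S]$. Powers preserve elementary embeddings, and $Y\prec\Psi Y$. For a $k$-cube $\mathbf Y$, let $\Sigma_K\mathbf Y$ be the $(k+1)$-cube $(\mathbf Y[K];Y)$.

Fix a countable $n$-cube $\mathbf N=(N;F_1,\dots,F_n)$ and a tuple $c$ in $N$ whose type over $B(\mathbf N)$ is not isolated. Put $M=F_1\cap\dots\cap F_n$.

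**Lemma 3.3.** *There is an elementary embedding $N\to M[\{s_1<\dots<s_n\}]$ with the following property. Let $K_j\ni s_j$ be linear orders, and put $\mathbf C=\Sigma_{K_1}\cdots\Sigma_{K_n}M$. Then the faces of $\mathbf N$ map into the corresponding faces of $\mathbf C$, and for every power $\Psi$,*
$$\Psi N\perp_{\partial\Psi\mathbf N}\partial\Psi\mathbf C.$$

*Proof.* Let $\mathbf N_k$ be the $k$-cube induced by $F_1,\dots,F_k$ on $F_{k+1}\cap\dots\cap F_n$. Thus $\mathbf N_0=M$ and $\mathbf N_n=\mathbf N$.

With its last face forgotten, $\mathbf N_{k+1}$ is a countable elementary extension of $\mathbf N_k$. So it embeds elementarily over $\mathbf N_k$ into the $\aleph_1$-saturated structure $\mathbf N_k[\{s_{n-k}\}]$. We obtain $L$-elementary inclusions, taking faces into faces,
$$\mathbf N_n\subseteq\Sigma_{K_1}\mathbf N_{n-1}\subseteq\Sigma_{K_1}\Sigma_{K_2}\mathbf N_{n-2}\subseteq\dots\subseteq\mathbf C.$$
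It suffices to prove the corresponding assertion for each step.

Write $\mathbf N_{k+1}=(Y;H,G)$ and $\Sigma_{K_{n-k}}\mathbf N_k=(Y';H',G)$. Here $H$ and $H'$ are lists of $k$ faces, and $(Y;H)\prec(Y';H')$. We also write $H$ and $H'$ for the unions of these lists.

Put $r=n-k-1$. For $Z\subseteq Y'$, let $Z^*=\Psi(Z[K_r]\cdots[K_1])$, and let $Z^l$ be the same expression with $[K_l]$ omitted. The two boundaries to be compared are
$$\partial=H^*\cup G^*\cup\bigcup_{1\le l\le r}Y^l,\qquad \partial'=H'^*\cup G^*\cup\bigcup_{1\le l\le r}Y'^l.$$
We must prove $Y^*\perp_\partial\partial'$. Put
$$D_l=\partial\cup H'^*\cup\bigcup_{j>l}Y'^j,$$
so that $D_0=\partial'$. By $(\mathrm{At}_k)$ and Lemma 2.1 we have $Y^*\perp_{H^*}H'^*$. Hence $Y^*\perp_\partial D_r$.

For $1\le l\le r$, consider the $(n-l)$-cube $\mathbf Q=\Sigma_{K_{l+1}}\cdots\Sigma_{K_r}(Y';H',Y)$ and the elementary inclusion
$$\Psi(\mathbf Q[K_{l-1}]\cdots[K_1])\prec\Psi(\mathbf Q[K_l]\cdots[K_1]).$$
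The smaller cube has universe $Y'^l$, and its boundary lies in $D_l$. The boundary of the larger cube contains $D_l\cup Y^*$. So $(\mathrm{At}_{n-l})$ gives $Y'^l\perp_{D_l}Y^*$. By symmetry, $Y^*\perp_{D_l}D_{l-1}$. Combining these relations for $l=r,\dots,1$ proves the lemma. ∎

### Proof of Proposition 3.2

Order products lexicographically. Order the power set $\mathcal P(w)$ of a finite order lexicographically by characteristic functions. Define
$$E_0(S)=M[S],\qquad E_{k+1}(S)=\varinjlim_{w\subseteq S\text{ finite}}E_k(w\times\mathbb Q)[\mathcal P(w)].$$
Identifying $s$ with $(s,0)$ gives $E_k(S)\prec E_{k+1}(S)$. Let $\widehat E=\bigcup_kE_k$. Łoś's theorem gives the following.

> **Descent.** Let $a\in E_k(S)$ and $b_i\in E_l(S_i)$, where $S_i\subseteq S$ and $l\ge k$. Any formula true of $(a,b_1,\dots,b_m)$ is true of some $(a,b_1',\dots,b_m')$ with $b_i'\in E_k(S_i\times\mathbb Q^{l-k})$.

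We first prove (E1)–(E3) for $\widehat E$, reading "wide" as "has a splitting tree".

**(E1).** Let $S=X+J_1+\dots+J_n$ be countable and simple. Choose $s_j\in J_j$ and embed $N$ in $E_0(S)$ by Lemma 3.3. Suppose that a formula $\chi$ isolates $\operatorname{tp}(c/\partial S\cup A(S))$.

Choose $k$ and a finite $w\subseteq S$ such that each parameter of $\chi$ lies in $P(E_k(w))$ or in some $E_k(w-J_j)$. Choose $\xi\in X$ above $w\cap X$. By the definition of $E_k$, there is a power $\Phi$ with compatible inclusions
$$E_k(S')\subseteq\Phi(M[S'\times\mathbb Q^k])\qquad(S'\subseteq S).$$
Let $K_j=J_j\times\mathbb Q^k$, let $\mathbf C$ be as in Lemma 3.3, and put $\Psi Y=\Phi(Y[(w\cap X)\times\mathbb Q^k])$. We work inside $\Phi(C[X\times\mathbb Q^k])$, which contains $E_k(S)$.

Write $B=B(\mathbf N)$. The parameters of $\chi$ lie in $\partial\Psi\mathbf C\cup P$. By Lemma 3.3 and (1.1), some formula $\chi'$ over $\Psi B$ is true of $c$ and implies $\chi$. In particular, $\chi'$ implies the type of $c$ over $B[\{\xi\}]$, since this set lies in $\partial S\cup A(S)$.

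We claim that for each $\varphi(x,y)$, some formula of $\operatorname{tp}(c/B)$ decides all instances of $\varphi$ over $B$. Otherwise, choose $b_i$ in $B$ such that the first $i$ formulas of $\operatorname{tp}(c/B)$ do not decide $\varphi(x,b_i)$. Let $b$ be the class of $(b_i)$ in $B[\{\xi\}]$. Then $\chi'$ decides $\varphi(x,b)$. Apply Łoś's theorem to the outer power $\Psi$ in $\Psi(N[\{\xi\}])$. It gives a formula of $\operatorname{tp}(c/B)$ that decides $\varphi(x,b)$, and hence decides $\varphi(x,b_i)$ for almost all $i$. This is a contradiction.

By elementarity, the formulas given by the claim also decide all instances over $\Psi B$. One of them therefore implies $\chi'$, and so isolates $\operatorname{tp}(c/B)$. This contradicts the choice of $c$.

**(E2).** Let $D$ be defined over $E_k(w)$, where $w\supseteq u$. Choose distinct $d_i\in D$ in $E_k(w)^{\rm eq}$, for $i<\omega$. Let $d$ be the class of $(d_i)$ in the ultrapower $E_k(w\times\mathbb Q)[\{u\}]\subseteq E_{k+1}(w)$.

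Suppose that $d$ is definable from elements whose supports do not contain $u$. By descent, we may take these elements at level $k+1$. For some finite order $v$, with $Y=E_k(v\times\mathbb Q)$, they then lie in the elementary submodel $Y[\mathcal P(v)-\{u\}]$ of $Y[\mathcal P(v)]$. But $d$ is represented by an injective function of the coordinate $u$ alone. So it does not belong to the imaginary expansion of this submodel, a contradiction.

**(E3).** Let the parameters of $R$ lie in $E_k(w)$, where $w$ meets every nonempty piece of $S$. Take a splitting tree for $R(x,q)$. Replace $q$ and the parameters of the tree by variables, each required to lie in $P$ or in a specified face. This gives a countable set of conditions that is finitely satisfiable in $\widehat E(S)$.

By descent, the first $i$ conditions have a solution in $E_k(S\times\mathbb Q^m)$ for some $m$. Moving finite supports within their pieces, over $w$, gives a solution in $E_k(w\times\mathbb Q)$ that respects the faces. The class of this sequence of solutions in
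$$E_k(w\times\mathbb Q)[\{\emptyset\}]\subseteq E_{k+1}(w)$$
satisfies all the conditions.

**Countability.** Take a countable elementary submodel $\mathfrak h$ of a sufficiently large $H(\lambda)$, containing the restriction of $\widehat E$ to finite ordinals. Put $E(m)=\widehat E(m)\cap\mathfrak h$ for $m<\omega$, and extend by direct limits. Then $E(S)=\widehat E(S)\cap\mathfrak h$ for countable $S\in\mathfrak h$, and every countable shape has a copy in $\mathfrak h$.

By elementarity, $\mathfrak h$ contains the required witnesses: a tuple with non-isolated type for (E1), the element $d$ for (E2), and the tuple $q$ with its countable tree for (E3). So $E$ has all three properties. ∎

Fix this functor $E$ from now on.

## 4. A dichotomy

A set of tuples of a fixed length is *thin over $B$* if it realises only finitely many types over $bP$ for each finite $b\subseteq B$. A formula is thin if its set of solutions in $\mathfrak M$ is thin.

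Suppose that $S'\prec S$ and that a formula over $E(S')$ is thin over $\partial S'$. Then it is thin over $\partial S$, because finite supports can be moved into $S'$ while fixing a support of its parameters.

For a formula $\varphi(x,z,y)$, let $g_\varphi(a,b)$ be the canonical parameter of the set $\varphi(a,b,P)$. These values determine $\operatorname{tp}(a/bP)$. If $a,b$ lie in a model $N$, then $g_\varphi(a,b)\in\operatorname{dcl}^{\rm eq}(P(N))$ by (1.1).

**Lemma 4.1.** *Let $N$ be a model, $A=P(N)$ and $B\subseteq N$. Let $\theta(x)$ be a formula over $A\cup B$.*

1. *If $\theta$ is thin over $B$, then $B\cup a$ is $A$-complete for every $a\models\theta$.*
2. *Otherwise, some $g_\varphi(x,b)$ with $b\subseteq B$ takes infinitely many values on $\theta$.*

*Proof.* Let $b\subseteq B$ be finite and contain the parameters of $\theta$ outside $A$.

(1) Finitely many functions $g_\varphi(x,b)$ separate the finitely many types over $bP$ realised in $\theta$. By elementarity, each of these types is realised in $N$. So $ab$ is $A$-complete.

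(2) Suppose that every $g_\varphi(x,b)$ has finite range on $\theta$. A complete type over $bP$ containing $\theta$ is then implied by countably many formulas, those specifying these values. It is therefore realised, and so isolated by (1.1). By compactness there are only finitely many such types. ∎

We distinguish two cases.

**Case I.** There are a countable $n$-shape $W$, a finite tuple $c_0$ in $E(W)$, and a consistent formula $\psi$ over $\partial W\cup A(W)\cup c_0$ with the following property. No consistent formula over this set that implies $\psi$ is thin over $\partial W\cup c_0$.

**Case II.** Case I fails.

Case I needs no further preparation. **For the rest of this section we assume Case II.**

If a countable $n$-shape $S$ is not atomic, Lemma 1.1 gives a consistent formula over $\partial S\cup A(S)$ that belongs to no isolated type. By Case II it has a consistent thin strengthening. Thus:

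> **(4.1)** If a countable $n$-shape $S$ is not atomic, some formula over $\partial S\cup A(S)$ is both wide and thin over $\partial S$.

**Lemma 4.2.** *Let $S$ be a countable $k$-shape with $k\le n$, and let $a$ be a finite tuple in $E(S)$. Some finite $e\subseteq\partial S$ **controls** $a$, in the following sense. Every set of tuples from $\partial S$ that realises finitely many types over $eP$ realises finitely many types over $eaP$.*

*Proof.* If $k<n$, atomicity gives $e$ with $a\perp_e\partial S$, and this suffices.

Let $k=n$. Using Case II, choose $a_1,a_2,\dots$ in $E(S)$ so that each $a_i$ satisfies a formula $\theta_i$ over $\partial S\cup A(S)\cup a_{<i}$ that is thin over $\partial S\cup a_{<i}$. By bookkeeping, arrange that $\partial S\cup A(S)\cup\{a_1,a_2,\dots\}$ is an elementary submodel. It equals $E(S)$ by 1-cardinality.

It remains to control $a_{\le m}$ by any finite $e\subseteq\partial S$ containing the parameters from $\partial S$ of $\theta_1,\dots,\theta_m$. For $i\le m$ and $z$ in $\partial S$, the set
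$$\{\operatorname{tp}(a'z/ea_{<i}P):a'\models\theta_i\}$$
is finite and depends only on $\operatorname{tp}(z/ea_{<i}P)$. So finitely many types of $z$ over $ea_{<i}P$ give only finitely many over $ea_{\le i}P$. Induction on $i$ finishes the proof. ∎

**Lemma 4.3.** *The countable full $n$-shape is not atomic.*

*Proof.* We start from (E1) and fill the empty pieces one at a time. Let $S$ be a countable non-atomic $n$-shape with $X_{i+1}$ empty. Let $S'$ be obtained by inserting a countable DLO $V$ as the piece $X_{i+1}$. We show that $S'$ is not atomic.

Take $\theta$ as in (4.1), and let $Z$ be its set of solutions in $E(S)$. For $0\le l\le i$, put
$$C_l=\partial S\cup\bigcup_{j>l}E(S'-J_j).$$
We prove by downward induction on $l$ that $Z$ is thin over $C_l$.

Let $S''$ be the shape on the order $S'$ in which $J_i+V$ is a single direction. Then $S\prec S''$ and $C_i\subseteq\partial S''$. This gives the case $l=i$.

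Suppose that $Z$ is thin over $C_l$, where $l\ge1$, and let $a$ be a tuple in $E(S'-J_l)$. Let $S^{(l)}$ be the shape on the order $S'$ with directions
$$J_{l+1},\dots,J_i,\ V,\ J_{i+1},\dots,J_n.$$
It has at most $n$ directions, and
$$\partial S^{(l)}=E(S)\cup\bigcup_{j>l}E(S'-J_j)\supseteq Z\cup C_l.$$
Choose $e\subseteq\partial S^{(l)}$ controlling $a$. The interval $J_l$ lies in the first piece of $S^{(l)}$ and is preceded by a DLO. So some automorphism of $S^{(l)}$ fixes a support of $a$ and moves the supports of $e$ off $J_l$. We may therefore assume that $e\subseteq C_l$.

For finite $b\subseteq C_l$, the tuples $zb$ with $z\in Z$ realise finitely many types over $eP$. Hence they realise finitely many over $eaP$. Thus $Z$ is thin over $C_{l-1}$.

We conclude that $Z$ is thin over $C_0=\partial S'$. Each of the uncountably many types over $\partial S\cup A(S)$ containing $\theta$ is finitely satisfiable in $Z$. Extend it to a type over $\partial S'\cup A(S')$ that is finitely satisfiable in $Z$, and let $a$ realise the extension.

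For finite $b\subseteq\partial S'$, the set $Z$ is covered by finitely many formulas over $b\cup A(S')$, each isolating the type over $bP$ of an element of $Z$. The tuple $a$ satisfies one of them. So $\partial S'\cup a$ is $A(S')$-complete. Only countably many types over a countable set are isolated, so Lemma 1.1 shows that $S'$ is not atomic. ∎

In Case II, let $W$ denote the countable full $n$-shape.

**Lemma 4.4.** *There are a formula $\theta$ over $\partial W\cup A(W)$ that is thin over $\partial W$, a finite tuple $c_0$ in $E(W)$, and an $L$-formula $R(x,y,z)$ with the following property. For $\alpha<\omega_1$ there are tuples $q_\alpha$ in $P$ and complete types $t_\alpha\ni\theta$ over $\partial W\cup A(W)$ such that:*

- *$t_\alpha$ is consistent with $R(x,q_\alpha,c_0)$;*
- *$t_\alpha$ is inconsistent with $R(x,q_\beta,c_0)$ for all $\beta<\alpha$.*

*Proof.* Take $\theta$ from (4.1) and Lemma 4.3. Below, $y$ ranges over tuples from $P$. We claim that there is a formula $R(x,y)$ over $E(W)$ such that $\exists yR$ is wide and implies $\theta$, while no $R(x,q)$ with $q$ in $A(W)$ is wide.

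Suppose not. Let $\psi$ be a wide formula over $E(W)$ implying $\theta$, and let $\varphi(x,y)$ be any formula over $E(W)$. Then either $\psi\wedge\neg\exists y\varphi$ is wide, or $\psi\wedge\varphi(x,q)$ is wide for some $q$ in $A(W)$. Also, $\psi\wedge x\ne b$ is wide for every $b$.

Meeting these countably many requirements in turn gives a tuple $a$ outside $E(W)$ such that $E(W)\cup a$ is $A(W)$-complete. This contradicts 1-cardinality and proves the claim.

Let $c_0$ be the parameters of $R$. By (E3), each $R(x,q)$ with $q$ in $P$ is consistent with only countably many types over $\partial W\cup A(W)$. Since $\exists yR$ is consistent with uncountably many, we can choose $t_\alpha$ and $q_\alpha$ recursively. ∎

## 5. Twisted models

Let $I=\omega_{n+1}\times\mathbb Q$, and assume $E(I)\prec\mathfrak M$. A *block* is a set $\{\xi\}\times\mathbb Q$. A *filling* of a shape $S\subseteq I$ is a model $N\supseteq\partial S$ with $P(N)=A(S)$.

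**Lemma 5.1.** *Let $S'\prec S$ be $k$-shapes, with $k<n$ and $|S'|\le\aleph_{n-1-k}$. Let $N'$ be a filling of $S'$. There is a $P$-map $g$ on $E(S)$ that fixes $\partial S$ pointwise and maps $E(S')$ onto $N'$. In particular, $N'$ extends to the filling $g(E(S))$ of $S$.*

*If $S'$ is countable, $g$ can also be chosen to fix a given finite subset of $E(S')\cap N'$.*

*Proof.* By Lemma 2.2, the identity on $\partial S'\cup A(S')$ extends to an elementary embedding $E(S')\to N'$. In the countable case we may also fix the given finite set, since atomicity survives naming finitely many elements. The embedding is onto by 1-cardinality, and it is a $P$-map by (1.1). By Lemma 2.1 it glues with the identity on $\partial S$. Extend the result to $E(S)$. ∎

Recall that in each of the two cases we have fixed an $n$-shape $W$. For $0\le m\le n$, an *$m$-configuration* is a suborder
$$S=X+X_{m+1}+J_{m+1}+\dots+X_n+J_n+X_{n+1}$$
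of $I$ such that:

- every summand is a union of blocks, and each $J_j$ is a single block;
- $|S|\le\aleph_m$, and $X$ has cofinality $\omega_m$;
- for $j\ge2$, the summand $X_j$ is empty exactly when the corresponding piece of $W$ is empty, and $X_1$ is empty.

We regard $S$ as an $(n-m)$-shape with first piece $X+X_{m+1}$.

A *tame embedding* of a filling $N$ of $S$ is an elementary map $f:N\to E(I)$ that fixes $A(S)$ pointwise and satisfies
$$f(E(S-J_j))\subseteq E(I-J_j)\qquad(m<j\le n).$$
The filling is *twisted* if it has no tame embedding. Our aim is a twisted filling of an $n$-configuration.

For $m\ge1$, write an $m$-configuration $S$ as the union of a continuous increasing chain $(S_i)_{i<\omega_m}$. We take each $S_i\prec S$ to be a union of blocks, of size at most $\aleph_{m-1}$, meeting every nonempty summand. Since $X$ has cofinality $\omega_m$, we can arrange that $X\cap S_{i+1}$ contains a block $J^i$ above $X\cap S_i$. Put $S_i'=S_i\cup J^i$. We call these data a *filtration* of $S$.

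### The first step in Case I

**Lemma 5.2.** *In Case I, every $0$-configuration $S$ has a twisted filling.*

*Proof.* Identify $S$ with the isomorphic shape $W$. Put $A=A(S)$ and $B=\partial S\cup c_0$. Choose finite sets $u_k\subseteq S$, with $|u_k|\ge k$, that meet every direction. Starting with $\theta_0=\psi$, we construct successively stronger consistent formulas $\theta_k$ over $A\cup B$.

The formula $\theta_k$ is not thin over $B$. By Lemma 4.1, some function $g_{\varphi_k}(x,b_k)$ with $b_k\subseteq B$ has infinite range on it. Apply (E2) to this range and to $u_k$. We obtain
$$d_k=g_{\varphi_k}(a_k,b_k)\in\operatorname{dcl}^{\rm eq}(A),\qquad a_k\in\theta_k(E(S)).$$
Let $b'\subseteq B$ be finite and contain $b_k$, the parameters of $\theta_k$ outside $A$, and the first $k$ elements of $B$. Let $\theta_{k+1}$ be a formula over $b'\cup A$ isolating $\operatorname{tp}(a_k/b'P)$.

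Let $a$ realise all the $\theta_k$. Then $B\cup a$ is $A$-complete, so it lies in a filling $N$. Moreover, $g_{\varphi_k}(a,b_k)=d_k$ for every $k$.

Suppose that $f$ is a tame embedding of $N$, and let $w$ be a finite support of $f(ac_0)$. Since $f$ fixes $A$,
$$d_k=g_{\varphi_k}(fa,fb_k)\in\operatorname{dcl}^{\rm eq}\Big(E(w)\cup\bigcup_jE(I-J_j)\Big).$$
For $k>|w|$, the set $u_k$ is contained neither in $w$ nor in any $I-J_j$. This contradicts the choice of $d_k$. ∎

### The first step in Case II

**Lemma 5.3.** *In Case II, every $1$-configuration $S$ has a twisted filling.*

*Proof.* Fix a filtration of $S$ and the data of Lemma 4.4. Identify each block with $\mathbb Q$. For $2\le j\le n$, consider the intervals
$$J_{j,0}=(0,1),\qquad J_{j,1}=(2,3),\qquad \widetilde J_j=(\sqrt2,\infty)$$
of $J_j$. Let $\widetilde S$, $\widetilde S_\alpha$ and $\widetilde S'_\alpha$ be the $(n-1)$-shapes on $S$, $S_\alpha$ and $S'_\alpha$ with directions $\widetilde J_2,\dots,\widetilde J_n$. Then $\partial S\subseteq\partial\widetilde S$.

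Let $\varepsilon$ range over $\{0,1\}^{\{2,\dots,n\}}$, and write $\mathbf 1=(1,\dots,1)$. If $n=1$, the only value is $\varepsilon=\mathbf 1$.

For $\alpha<\omega_1$, form a full $n$-shape $W_{\alpha,\varepsilon}$ from $S_0$ by adding $J^\alpha$ as the first direction and replacing each $J_j$ by $J_{j,\varepsilon_j}$. These shapes are canonically isomorphic, by translations on the directions and the identity elsewhere. Fix isomorphisms $\kappa_{\alpha,\varepsilon}:W\to W_{\alpha,\varepsilon}$ compatible with the canonical ones. Note that $E(W_{\alpha,\varepsilon})\subseteq\partial\widetilde S$ when $\varepsilon\ne\mathbf 1$.

**Step 1: the filling.** We build a continuous chain of fillings $N_\alpha$ of $\widetilde S_\alpha$, starting with $N_0=E(S_0)$. Suppose that $N_\alpha$ is given.

Declaring $J^\alpha$ to be an additional direction makes $\widetilde S'_\alpha$ an $n$-shape, with $W_{\alpha,\mathbf 1}\prec\widetilde S'_\alpha$. So $\kappa_{\alpha,\mathbf 1}\theta$ is thin over the boundary of this $n$-shape, which is $E(S_\alpha)\cup\partial\widetilde S'_\alpha$. The parameters of this formula lie in $P\cup\partial\widetilde S'_\alpha\cup N_0$.

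Apply Lemma 5.1 to $N_\alpha$, choosing $g$ to fix these parameters. It follows that $\kappa_{\alpha,\mathbf 1}\theta$ is thin over $N_\alpha\cup\partial\widetilde S'_\alpha$, which is a subset of $g(E(S'_\alpha))$.

Let $a_\alpha$ realise $\kappa_{\alpha,\mathbf 1}t_\alpha$. By Lemma 4.1, $N_\alpha\cup a_\alpha$ lies in a filling of $\widetilde S'_\alpha$. Extend that filling to $N_{\alpha+1}$ by Lemma 5.1.

The union $N$ of the chain is a filling of $\widetilde S$, and hence of $S$. It contains the tuples
$$c_{\alpha,\mathbf 1}=a_\alpha,\qquad c_{\alpha,\varepsilon}=\kappa_{\alpha,\varepsilon}c_0\quad(\varepsilon\ne\mathbf 1).$$
Suppose, for a contradiction, that $f$ is a tame embedding of $N$ as a filling of $S$.

**Step 2: two stages that look alike.** Choose a countable union of blocks $K_0\supseteq S_0$ with $f(N_0)\subseteq E(K_0)$. For each $\alpha$, choose a finite union of blocks $w_\alpha\supseteq J^\alpha$ such that all $f(c_{\alpha,\varepsilon})$ lie in $E(w_\alpha)$.

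The blocks are well ordered, so a finite tuple of blocks has only countably many possible order types over $K_0$. Also, each $E(w_\alpha)$ is countable. Hence there are $\beta<\alpha$ and an isomorphism $K_0\cup w_\beta\to K_0\cup w_\alpha$ that fixes $K_0$, preserves rational coordinates, maps $J^\beta$ to $J^\alpha$, and maps each $f(c_{\beta,\varepsilon})$ to $f(c_{\alpha,\varepsilon})$.

Choose a countable union of blocks $K\supseteq K_0\cup w_\alpha\cup w_\beta$ such that
$$f(E(S_{\alpha+1}-J_j))\subseteq E(K-J_j)\qquad(2\le j\le n).$$
Amalgamate two copies of the order of blocks of $K$ along the isomorphism just found. This gives a countable order $K^*$, made of blocks, and blockwise embeddings $\rho_\alpha,\rho_\beta:K\to K^*$. They agree on $K_0$, which we identify with its image. They send $J^\alpha$ and $J^\beta$, respectively, to the same block, and
$$\rho_\alpha f(c_{\alpha,\varepsilon})=\rho_\beta f(c_{\beta,\varepsilon}).$$

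Regard $K^*$ as a full $(n-1)$-shape with directions $J_2,\dots,J_n$. Let $\tau_\varepsilon$ be its automorphism that translates $J_j$ by $2$ when $\varepsilon_j=0$ and is the identity elsewhere.

Let $\gamma$ range over $\{\alpha,\beta\}$. The embedding $\tau_\varepsilon\rho_\gamma\kappa_{\gamma,\varepsilon}:W\to K^*$ does not depend on $\gamma$ or $\varepsilon$. Identify $W$ with its image, and embed $E(K^*)$ in $\mathfrak M$ over $E(W)$. Put
$$A=A(W),\qquad F_j=E(W-J_j)\ \ (j\ge1),\qquad F_j^*=E(K^*-J_j)\ \ (j\ge2),$$
where $J_1$ is the first direction of $W$. Let $H=\bigcup_{j\ge2}F_j$ and $H^*=\bigcup_{j\ge2}F_j^*$. Define
$$f_{\gamma,\varepsilon}=\tau_\varepsilon\rho_\gamma f\kappa_{\gamma,\varepsilon}\quad\text{on }\partial W\cup A,\qquad \sigma_\varepsilon=\tau_\varepsilon\rho_\gamma f(c_{\gamma,\varepsilon}).$$
The tuple $\sigma_\varepsilon$ does not depend on $\gamma$. With $t=\operatorname{tp}(c_0/\partial W\cup A)$, we have:

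- (a) $f_{\gamma,\varepsilon}$ fixes $A$, so it is a $P$-map.
- (b) For $j\ge2$, it maps $F_j$ into $F_j^*$, and its restriction to $F_j$ does not depend on $\varepsilon_j$. This is where tameness is used.
- (c) Its restriction to $F_1$ does not depend on $\gamma$, because $f(N_0)\subseteq E(K_0)$.
- (d) $\sigma_\varepsilon$ realises $f_{\gamma,\varepsilon}(t)$ when $\varepsilon\ne\mathbf 1$, and $\sigma_{\mathbf 1}$ realises $f_{\gamma,\mathbf 1}(t_\gamma)$.

**Step 3: extending the maps.** For nonempty $s\subseteq\{2,\dots,n\}$, put $F_s=\bigcap_{j\in s}F_j$ and $F_s^*=\bigcap_{j\in s}F_j^*$. With faces indexed by $j\in\{2,\dots,n\}-s$, Lemma 3.1 gives elementary inclusions of cubes of dimension at most $n-2$:
$$(F_s;F_{s\cup\{j\}})\prec(F_s^*;F^*_{s\cup\{j\}})\prec(E(K^*);F_j^*).\tag{5.1}$$

By downward induction on $|s|$ we define $P$-maps $h^s_{\gamma,\varepsilon}$ permuting $F_s^*$. Each will extend $f_{\gamma,\varepsilon}|F_s$ and all $h^r_{\gamma,\varepsilon}$ with $r\supsetneq s$. It will not depend on $\varepsilon_j$ for $j\in s$.

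First note that such maps glue over any upward closed family of sets. To see this, remove a minimal member $s$ from the family and use induction. The remaining domains contain each $F^*_{s\cup\{j\}}$ with $j\notin s$, and they lie in $\bigcup_{j\notin s}F_j^*$. So Lemma 2.1 applies to the second inclusion in (5.1).

Now fix $s$. The maps $h^r_{\gamma,\varepsilon}$ with $r\supsetneq s$ glue to a $P$-map. By the first inclusion in (5.1), this map glues with $f_{\gamma,\varepsilon}|F_s$. Adding $F_s$ as a last face to the middle cube of (5.1) gives a countable cube of dimension at most $n-1$. By Lemma 2.2, the glued map extends to an elementary self-embedding of $F_s^*$ fixing $P(F_s^*)$. It is onto by 1-cardinality. The data do not depend on $\varepsilon_j$ for $j\in s$, so we can choose the extension independently of those coordinates. This completes the induction.

As $(n-1)$-shapes, $W-J_1\prec K^*$. Hence $F_1\perp_{F_1\cap H}H^*$, and
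$$h_{\gamma,\varepsilon}=(f_{\gamma,\varepsilon}|F_1)\cup\bigcup_sh^s_{\gamma,\varepsilon}$$
is a $P$-map on $F_1\cup H^*$. By (c), its range does not depend on $\gamma$. Therefore
$$\pi_\varepsilon=h_{\alpha,\varepsilon}^{-1}h_{\beta,\varepsilon}$$
is a $P$-map permuting $F_1\cup H^*$. It fixes $F_1$ pointwise and preserves each $F_j^*$. Its restriction to $F_j^*$ does not depend on $\varepsilon_j$.

**Step 4: $\pi_{\mathbf 1}$ lies in the group generated by the other $\pi_\varepsilon$.** Replace the family $(\pi_\varepsilon)$ by the family of differences
$$\pi_{0\varepsilon'}^{-1}\pi_{1\varepsilon'},\qquad \varepsilon'\in\{0,1\}^{\{3,\dots,n\}}.$$
These differences fix $F_1\cup F_2^*$ pointwise. For $j\ge3$, their restrictions to $F_j^*$ still do not depend on $\varepsilon_j$.

Repeat this in each remaining coordinate. The result is the identity on $F_1\cup H^*$, expressed as a word in which $\pi_{\mathbf 1}$ occurs exactly once. Solving for $\pi_{\mathbf 1}$ proves the assertion. If $n=1$, then $\pi_{\mathbf 1}$ is already the identity.

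**Step 5: the contradiction.** Suppose that $\partial W\cup a$ is $A$-complete. We claim that $\operatorname{tp}(a/\partial W\cup A)$ has a unique extension to $F_1\cup H^*\cup P$.

Regard $W$ as an $(n-1)$-shape by forgetting its first direction. It is then atomic, its boundary is $H$, and $W\prec K^*$. For finite $b\subseteq F_1$, the type $\operatorname{tp}(ab/H\cup A)$ is isolated by Lemma 1.1. By Lemma 2.1 it implies $\operatorname{tp}(ab/H^*\cup P)$. This proves the claim.

The claim applies to $t$, and by Lemma 4.1 to $t_\alpha$ and $t_\beta$. Denote the unique extensions by $t^*$, $t_\alpha^*$ and $t_\beta^*$. By (d), pulling back the type of $\sigma_\varepsilon$ along $h_{\gamma,\varepsilon}$ gives $t^*$ if $\varepsilon\ne\mathbf 1$, and $t_\gamma^*$ if $\varepsilon=\mathbf 1$. Thus
$$\pi_\varepsilon t^*=t^*\quad(\varepsilon\ne\mathbf 1),\qquad \pi_{\mathbf 1}t_\beta^*=t_\alpha^*.$$
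By Step 4, $\pi_{\mathbf 1}t^*=t^*$ as well. This means that $\pi_{\mathbf 1}\cup\mathrm{id}_{c_0}$ is a $P$-map.

Choose $a\models t_\beta$ with $R(a,q_\beta,c_0)$, and extend this $P$-map to $a$. The image of $a$ realises $t_\alpha$ and satisfies $R(x,q_\beta,c_0)$. Since $\beta<\alpha$, this contradicts Lemma 4.4. ∎

### Removing a face

**Lemma 5.4.** *Let $1\le m\le n$. If every $(m-1)$-configuration has a twisted filling, then so does every $m$-configuration $S$.*

*Proof.* Fix a filtration of $S$. Let $\Gamma$ be the stationary set of $i<\omega_m$ such that $i>\omega_{m-1}$ and $\operatorname{cf}i=\omega_{m-1}$.

For $i\in\Gamma$, the order $S_i'$ becomes an $(m-1)$-configuration when we put $J_m=J^i$. Indeed, $X\cap S_i$ has cofinality $\omega_{m-1}$. If a nonempty summand $X_m$ is required, we split $X\cap S_i$ at the supremum of the blocks $J^l$ with $l<\omega_{m-1}$. The boundary of this configuration is $E(S_i)\cup\partial S_i'$, where $\partial S_i'$ still refers to the $(n-m)$-shape.

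We build a continuous chain of fillings $N_i$ of $S_i$, starting with $E(S_0)$. Lemma 5.1 applies at every stage, since $|S_i|\le\aleph_{m-1}$. If $i\notin\Gamma$, use it to extend $N_i$ to $N_{i+1}$.

If $i\in\Gamma$, take a twisted filling $N_i^\sharp$ of the $(m-1)$-configuration above. Lemma 5.1 gives a $P$-map on $E(S_i)\cup\partial S_i'$ that fixes $\partial S_i'$ and maps $E(S_i)$ onto $N_i$. Extend it to a $P$-map $g_i$ on $N_i^\sharp$. Then $g_i(N_i^\sharp)$ contains $N_i$ and is a filling of the $(n-m)$-shape $S_i'$. Extend it to $N_{i+1}$ by Lemma 5.1.

Let $N=\bigcup_iN_i$, and suppose that $f$ is a tame embedding of $N$. Choose a finite support for each element of $f(N)$. The supports chosen for $f(N_i)$ meet fewer than $\aleph_m$ of the blocks $J^l$. By continuity, there is a club of $i<\omega_m$ for which they meet $J^l$ only when $l<i$.

Take $i\in\Gamma$ in this club. Then
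$$fg_i(E(S_i))=f(N_i)\subseteq E(I-J^i).$$
The map $g_i$ fixes $P$ and all the other faces pointwise. So $fg_i$ is a tame embedding of $N_i^\sharp$, a contradiction. ∎

**Proposition 5.5.** *There are two models of $T$ with the same $P$-part, of size at most $\aleph_n$, that are not isomorphic over it.*

*Proof.* Take an $n$-configuration $S$ with $X=\omega_n\times\mathbb Q$. By Lemmas 5.2–5.4 it has a twisted filling $N$. An $n$-configuration has no directions, so an isomorphism $N\to E(S)$ over $A(S)$ would be a tame embedding. ∎

## 6. Proofs of the main results

**Proof of Theorem A.** Assume (1). By the Fact in §1, $T$ is 1-cardinal and satisfies $(\mathrm{At}_0)$. If some $(\mathrm{At}_k)$ with $k\le n$ failed, Proposition 5.5 applied to the least such $k$ would contradict (1).

Assume (2), and let $h:P(M)\to P(M')$ be an isomorphism with $|P(M)|\le\aleph_n$. Then $|M|\le\aleph_n$, and $h$ is elementary by quantifier elimination. By Lemma 2.2 it extends to an elementary embedding $M\to M'$, which is onto by 1-cardinality.

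The last assertion is $\mathrm{Ex}(0,\aleph_{n+1})$, given by Lemma 2.3. ∎

**Proof of Theorem B.** By Theorem A, $T$ is 1-cardinal and satisfies $(\mathrm{At}_k)$ for all $k$. Lemma 2.3 gives $\mathrm{Ex}(0,\lambda)$ for every $\lambda$, which is the Gaifman property. Lemma 2.2 and 1-cardinality give relative categoricity, as above.

For (3), we may assume that $P(M)\prec P(N)$. By $\mathrm{Ex}'(0,|P(N)|)$ there is $M'\succ M$ with $P(M')=P(N)$. By (2), $M'$ is isomorphic to $N$ over $P(N)$. ∎

**Proof of Corollary C.** By Theorems A and B and Lemma 2.1, $T$ is relatively categorical exactly when it has no countable proper elementary pair with equal $P$-parts and all its countable cubes are atomic. This is a $\Pi^1_1$ statement about a code for $T$, so it is absolute. ∎
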